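\documentclass[reqno]{amsart}
\usepackage{amssymb,tikz-cd}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{exm}[thm]{Example}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Eq}{Eq}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pgc}{\mathrm{Pgc}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\CoInd}{\mathrm{CoInd}}
\newcommand{\Ss}{\mathbb{S}}
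\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cyc}{^{\wedge}_{\mathrm{cyc}}}
\newcommand{\rprod}{{\textstyle\prod'_k}\,}

\title{Twisted $\mathrm{TR}$ and the telescopic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ and every height $n+1\ge 2$, we determine the difference between the $T(n+1)$-local sphere and its cyclotomic completion. The sphere is glued, as a commutative algebra, from this completion and the localized topological restriction homology of the height $n$ cyclotomic tower, twisted by a generator of its Galois group. We deduce this from a universal statement, which computes the failure of hyperdescent for every $T(n+1)$-local $\Z_p$-Galois extension in terms of $\TR$ of the $T(n)$-local sphere. It follows that algebraic $K$-theory of rings of lower height detects a $T(n+1)$-local spectrum exactly when some $\Z_p$-extension fails hyperdescent with coefficients in that spectrum. The main tool is a K\"unneth theorem for localized $\TR$ which needs no finiteness hypothesis.
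\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $v_{n+1}$-periodic families in the stable stems are governed by the $T(n+1)$-local sphere $\Ss_{T(n+1)}$. Ravenel's telescope conjecture \cite{Rav} proposed a formula for this spectrum: it should be the $K(n+1)$-local sphere, and so be accessible through formal groups.

Burklund, Hahn, Levy and Schlank \cite{BHLS} showed that the formula is wrong whenever $n+1\ge 2$, and they located an error term. The cyclotomic extensions of \cite{CSY} define a smashing localization $(-)\cyc$ of $\Sp_{T(n+1)}$, called cyclotomic completion, through which $K(n+1)$-localization factors. What is proved in \cite{BHLS} is that
\[ C := \fib\big(\Ss_{T(n+1)} \to (\Ss_{T(n+1)})\cyc\big) \]
is nonzero, because its tensor product with a certain algebraic $K$-theory spectrum is nonzero. This leaves open what $C$ is, and how much of it $K$-theory sees. At height $2$, Devalapurkar, Hahn, Lee and Yuan \cite{DHLY} recently showed that $K$-theory sees all of it, in the sense that $L_{T(2)}K(L_{K(1)}\Ss)$ is descendable. In this paper we give a formula for $C$ itself, at all heights and primes.

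Let $A_j$ be the $j$th layer of the cyclotomic $\Z_p$-extension of $\Ss_{T(n)}$, and let $B_j$ be the $j$th layer of the cyclotomic $\Z_p$-extension of $\Ss_{T(n+1)}$. Put
\[ a := \colim_j \tau_{\ge 0}A_j, \]
and let $\gamma$ be the automorphism of $a$ given by the standard topological generator of the Galois group. We write $\TR(a;\gamma)$ for the topological restriction homology of $a$ with coefficients in the bimodule defined by $\gamma$. It is assembled from the Hochschild homology spectra $a\otimes_{a\otimes a}a$, twisted by the powers $\gamma^{p^k}$.

\begin{theorem}\label{thm:A}
Let $p$ be any prime and let $n\ge 1$. The square of commutative algebras
\[\begin{tikzcd}
\Ss_{T(n+1)} \ar[r]\ar[d] & L_{T(n+1)}\TR(a;\gamma) \ar[d]\\
(\Ss_{T(n+1)})\cyc \ar[r] & \big(L_{T(n+1)}\TR(a;\gamma)\big)\cyc
\end{tikzcd}\]
is a pullback. Moreover, $B_j\otimes L_{T(n+1)}\TR(a;\gamma)\simeq L_{T(n+1)}\TR(a;\gamma^{p^j})$ for every $j\ge0$.
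\end{theorem}

Thus the part of $\Sp_{T(n+1)}$ found in \cite{BHLS} is, as a tensor category, produced by trace methods from a connective ring of height $n$. The second assertion says that the two uses of the word ``cyclotomic'' in this subject are linked: the Galois tower of the sphere becomes the Frobenius tower of $\TR$. Corollary \ref{cor:fiber} restates the theorem additively, expressing $C$ as $L_{T(n+1)}\TC$ of one explicit cyclotomic spectrum.

\subsection{The universal failure of hyperdescent}

A $\Z_p$-Galois extension of a $T(n+1)$-local commutative algebra $R_0$ is a tower $R_0\to R_1\to\cdots$ of $C_{p^j}$-Galois extensions. Write $R_\infty$ for its colimit. We say that the tower satisfies \emph{hyperdescent} if $R_0\to R_\infty^{h\Z}$ is an isomorphism, and we call the fiber of this map the \emph{defect} of the tower. The defect of $B_\bullet$ is $C$.

There is a universal example. Put
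\[ \cO := \colim_k \Ss_{T(n+1)}^{BC_{p^k}}, \qquad \m := \fib\big(\cO\to \Ss_{T(n+1)}^{B\Z}\big). \]
A tower as above makes $R_0$ an $\cO$-algebra, and its defect is $\m\otimes_\cO R_0$. The ideal $\m$ is idempotent. Borrowing the language of almost ring theory, we call a map of $\cO$-modules an \emph{almost isomorphism} if it becomes invertible after applying $\m\otimes_\cO-$.

\begin{theorem}\label{thm:B}
There is a canonical map of commutative algebras
\[ \cO \to L_{T(n+1)}\TR(\tau_{\ge0}\Ss_{T(n)}), \]
and it is an almost isomorphism.
\end{theorem}

So every failure of $\Z_p$-hyperdescent at height $n+1$ is obtained by base change from $\TR$ of the height $n$ sphere. This determines the exact reach of $K$-theoretic methods in telescopic homotopy theory.

\begin{theorem}\label{thm:C}
The fiber of the coassembly map
\[ L_{T(n+1)}K\big(\Ss_{T(n)}^{B\Z}\big)\to L_{T(n+1)}K(\Ss_{T(n)})^{B\Z} \]
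is a countably infinite sum of copies of $\m$. For $X\in\Sp_{T(n+1)}$, the following are equivalent, where tensor products are $T(n+1)$-local:
\begin{enumerate}
\item $X\otimes L_{T(n+1)}K(R)=0$ for every $T(n+1)$-acyclic $\E_1$-ring $R$.
\item $X\otimes\m=0$.
\item $X\otimes R_0\to X\otimes R_\infty^{h\Z}$ is an isomorphism for every $T(n+1)$-local $\Z_p$-Galois extension.
\end{enumerate}
\end{theorem}

\subsection{The proof}

The natural input for $\TR$ with coefficients is a polygonic spectrum \cite{KMN}. To a connective polygonic spectrum $X$ we attach an $\cO$-module $\cF(X)$, which is just $L_{T(n+1)}\TR(X)$ if the terms of $X$ are $T(n+1)$-acyclic. Since $\TR$ is an infinite limit, one does not expect $\cF$ to respect colimits or tensor products. Our main technical result is that it almost does.

\begin{theorem}[K\"unneth theorem]\label{thm:D}
On connective polygonic spectra, $\m\otimes_\cO\cF(-)$ preserves colimits, and the maps
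\[ \cO\to\cF(\Ss), \qquad \cF(X)\otimes_\cO\cF(Y)\to\cF(X\otimes Y) \]
are almost isomorphisms.
\end{theorem}

The reason is connectivity. Each error term is a homotopy orbit spectrum for $C_{p^K}$, for arbitrarily large $K$, with a connectivity bound independent of $K$. The Euler classes generating $\m$ act by zero on such a spectrum.

Theorem \ref{thm:B} then follows in two steps. By purity for algebraic $K$-theory \cite{LMMT,CMNN}, the functor $\cF\circ\THH$ almost inverts $T(n)$-equivalences between connective $T(n+1)$-acyclic rings. As $\Ss_{T(n)}$ is $T(n)$-locally idempotent, Theorem \ref{thm:D} shows that its $\TR$ is almost an idempotent $\cO$-algebra. Next, a map to a Tate construction shows that this algebra is almost faithful, and a faithful idempotent algebra is the unit. Finally, Theorem \ref{thm:A} comes from Theorem \ref{thm:B} and cyclotomic redshift \cite{BMCSY}: twisting by $\gamma$ has the effect of identifying the universal $\Z_p$-extension with the cyclotomic one. No Lichtenbaum--Quillen property is used, and no homotopy group is computed.

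Several of these ideas have precursors. Antieau and Nikolaus \cite{AN} showed that $\TR$ is symmetric monoidal for a completed tensor product of Cartier modules. Theorem \ref{thm:D} says in part that the completion is almost invisible. Mapping $K$-theory to a Tate construction in order to raise height is an idea of Yuan \cite{Yuan}. Its height zero form is made precise by the description of $\THH(\Z_p)$ of Devalapurkar and Raksit \cite{DR}. The height zero model for Theorem \ref{thm:B} is the almost isomorphism between $A_{\mathrm{inf}}/\mu$ and the Witt vectors of $\cO_{\mathbb{C}_p}$ in \cite{BMS}.

\subsection{Height 2}

At height $2$, cyclotomic completion agrees with $K(2)$-localization \cite{DHLY}. Given this, Theorem \ref{thm:A} describes the whole $T(2)$-local sphere. The following is the only place where we use \cite{DHLY}.

\begin{cor}\label{cor:ht2}
Let $(a,\gamma)$ be $(\ell,\Psi^{1+p})$ if $p$ is odd and $(\mathrm{ko},\Psi^5)$ if $p=2$, where $\ell$ is the connective Adams summand. There is an isomorphism of commutative algebras
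\[ \Ss_{T(2)}\simeq \Ss_{K(2)}\times_{L_{K(2)}\TR(a;\gamma)}L_{T(2)}\TR(a;\gamma). \]
\end{cor}

\subsection{What remains open}

For $n+1\ge3$ our results fall short of a formula for all of $\Ss_{T(n+1)}$, since we do not determine its cyclotomic completion. Nor do we decide whether a nonzero spectrum can satisfy the conditions of Theorem \ref{thm:C} at those heights. That theorem turns the question into one about the spaces $BC_{p^k}$ alone. We also note that our argument identifies $C$ without showing that it is nonzero. That is the theorem of \cite{BHLS}.

\subsection{Contents}

Section \ref{sec:towers} sets up the ideal $\m$ and gives a criterion for a module to be almost zero. Section \ref{sec:kunneth} proves Theorem \ref{thm:D}. Section \ref{sec:coassembly} relates $\m\otimes_\cO\cF$ to the coassembly map in $K$-theory. Theorems \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:sphere}, and Theorem \ref{thm:A} in Section \ref{sec:main}.

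\subsection*{Notations and Conventions}

\begin{enumerate}
\item We fix a prime $p$ and an integer $n\ge1$. All spectra are $p$-complete, and so are all colimits and tensor products in $\Sp$. The unit is $\Ss$. Cyclotomic spectra are $p$-typical, as in \cite{NS,BHLS}.
\item We write $L=L_{T(n+1)}$ and $\one=L\Ss$. Colimits and tensor products of $L$-local objects are formed in $\Sp_{T(n+1)}$. Bounded above spectra and $T(n)$-local spectra are $L$-acyclic.
\item We fix a finite spectrum $V$ of type $n+1$ with a $v_{n+1}$-self map $v$, and put $V_*Y=\pi_*(V\otimes Y)$. Thus $V_*LY=v^{-1}V_*Y$. On $\Sp_{T(n+1)}$ the functor $V_*$ is conservative and preserves filtered colimits.
\item We write $C_{p^k}=\Z/p^k$, embedded in the circle group $\T$ in the standard way. For $j\le k$ we identify $C_{p^{k-j}}$ with the kernel of $C_{p^k}\to C_{p^j}$.
\item We freely use Kuhn's theorem \cite{Kuhn} that the norm $L(Y_{hG})\to (LY)^{hG}$ is an isomorphism for every finite group $G$ and every $Y\in\Sp^{BG}$. In particular $(-)^{hG}$ preserves colimits of $L$-local spectra.
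\end{enumerate}

\section{Towers and hyperdescent}\label{sec:towers}

In this section we attach an $\cO$-module to any tower of spectra with cyclic group actions, and show that $\m$ measures the failure of hyperdescent. The main result is Proposition \ref{prop:criterion}, which will dispose of every error term in the paper.

\subsection{Sections of a tower}

\begin{dfn}
A \emph{tower} $M$ is a sequence of objects $M_j\in\Sp^{BC_{p^j}}$, defined for all large $j$, with $C_{p^{j+1}}$-equivariant maps $M_j\to M_{j+1}$. Colimits and tensor products of towers are termwise. We put
\[ \Gamma(M):=\colim_j\,(LM_j)^{hC_{p^j}}\in\Sp_{T(n+1)}, \qquad M_\infty:=\colim_jM_j\in\Sp^{B\Z}. \]
\end{dfn}

The functor $\Gamma$ is lax symmetric monoidal and sends the constant tower $\Ss$ to $\cO$. So it takes values in $\cO$-modules.

\begin{lem}\label{lem:gamma}
As a functor to $\cO$-modules in $\Sp_{T(n+1)}$, $\Gamma$ preserves colimits and is symmetric monoidal.
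\end{lem}

\begin{proof}
The first claim follows from Kuhn's theorem. For the second we use the affineness theorem of \cite{BCSY}: for a finite $p$-group $G$, the functor $(-)^{hG}$ is a symmetric monoidal equivalence from $\Sp_{T(n+1)}^{BG}$ to $\one^{BG}$-modules. Apply this to $G=C_{p^j}$ and pass to the colimit over $j$.
\end{proof}

\begin{cnstr}
Let $q_j\colon B\Z\to BC_{p^j}$ be the projection. Its fiber $E_j=B(p^j\Z)$ is a circle on which $C_{p^j}$ acts by rotation. Define a tower $I$ by
\[ I_j:=\fib(\Ss\to\Ss^{E_j}). \]
The underlying spectrum of $I_j$ is $\Ss^{-2}$, and $I_j\to I_{j+1}$ has degree $p$. As $(\one^{E_j})^{hC_{p^j}}=\one^{B\Z}$, we have $\Gamma(I)=\m$.
\end{cnstr}

\begin{lem}\label{lem:defect}
For every tower $M$ there is a natural fiber sequence
\[ \m\otimes_\cO\Gamma(M)\to\Gamma(M)\to(LM_\infty)^{h\Z}. \]
The map $\m\otimes_\cO\m\to\m$ is an isomorphism.
\end{lem}

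\begin{proof}
Apply $\Gamma$ to $I\otimes M\to M\to\Ss^{E_\bullet}\otimes M$ and use Lemma \ref{lem:gamma}. The third term becomes $\colim_j(LM_j)^{h\Z}=(LM_\infty)^{h\Z}$. For the last claim take $M=I$, and note that $I_\infty=0$.
\end{proof}

An $\cO$-module $N$ is \emph{almost zero} if $\m\otimes_\cO N=0$. Such modules are closed under extensions, under colimits, and under tensoring with arbitrary $\cO$-modules.

\begin{exm}\label{exm:galois}
If $R_\bullet$ is a $\Z_p$-Galois extension, then $\Gamma(R_\bullet)=R_0$. So $R_0$ is an $\cO$-algebra, and by Lemma \ref{lem:defect} the defect of the extension is $\m\otimes_\cO R_0$.

One such extension is
\[ \cO_j:=\colim_k\one^{BC_{p^{k-j}}}=\Gamma(\Ss^{\Z/p^j}), \]
where $\Ss^{\Z/p^j}$ is viewed as an eventually constant tower. Indeed $\cO_j^{hC_{p^j}}=\cO$, and Lemma \ref{lem:gamma} gives $\cO_j\otimes_\cO\cO_j\simeq\prod_{C_{p^j}}\cO_j$. The unit $\cO\to\Gamma(\cO_\bullet)$ is an isomorphism, so the defect of this extension is $\m$.
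\end{exm}

\subsection{A vanishing criterion}

\begin{prop}\label{prop:criterion}
Let $M$ be a tower and let $c\in\Z$. Suppose that for all $j\le K$ there are $K'\ge j$ and a $c$-connective $D\in\Sp^{BC_{p^K}}$ such that the structure map
\[ M_j\to (M_{K'})^{hC_{p^{K'-j}}} \]
factors $C_{p^j}$-equivariantly through $D_{hC_{p^{K-j}}}$. Then $\Gamma(M)$ is almost zero.
\end{prop}

In particular, taking $K'=j$, it is enough that $M_j\simeq D_{hC_{p^{K-j}}}$.

\begin{proof}
By Lemmas \ref{lem:gamma} and \ref{lem:defect}, the map $\Gamma(I\otimes I\otimes M)\to\Gamma(I\otimes M)$ induced by $I\to\Ss$ on the first factor is an isomorphism onto $\m\otimes_\cO\Gamma(M)$. It therefore suffices to show that it is zero on $V_*$.

After multiplication by a power of $v$, every class in the source is the image under the norm of some
\[ y\in V_d\big((I_j\otimes I_j\otimes M_j)_{hC_{p^j}}\big). \]
Fix $y$, $j$ and $d$. For $K\ge j$, choose $K'$ and $D$ as in the statement. The map from the $j$th to the $K'$th term of the colimit defining $\Gamma(I\otimes M)$ factors through
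\[ \big(L(I_j\otimes D_{hC_{p^{K-j}}})\big)^{hC_{p^j}}\simeq L\big((I_j\otimes D)_{hC_{p^K}}\big). \]
So, writing $Y=V\otimes I_j\otimes D$, it is enough to show that
\begin{equation}\label{eq:euler}
\pi_d\big((I_j\otimes Y)_{hC_{p^K}}\big)\to\pi_d\big(Y_{hC_{p^K}}\big)
\end{equation}
vanishes when $K$ is large.

The map $I_j\to\Ss$ factors $C_{p^K}$-equivariantly as $I_j\to I_{j+1}\to\dots\to I_K\to\Ss$. Choose $e$ such that $p^e$ kills the identity of $V$. Then each map $I_i\otimes Y\to I_{i+e}\otimes Y$ is zero on underlying homotopy groups. Hence it is zero on the $E^2$-page of the homotopy orbit spectral sequence, and it strictly lowers the skeletal filtration on $\pi_d$ of the homotopy orbits. All the spectra $I_i\otimes Y$ are $c'$-connective for some $c'$ independent of $i$ and $K$, so this filtration is concentrated in the range $[0,d-c']$. Therefore \eqref{eq:euler} is zero once $K-j\ge e(d-c'+1)$.
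\end{proof}

\section{The K\"unneth theorem for \texorpdfstring{$\TR$}{TR}}\label{sec:kunneth}

In this section we prove Theorem \ref{thm:D}. We first recall the $p$-typical form of the polygonic spectra of \cite{KMN}, and then explain how functors on them give rise to towers.

\subsection{Preliminaries}

\begin{rec}
A \emph{polygonic spectrum} $X$ is a sequence $X_k\in\Sp^{BC_{p^k}}$, for $k\ge0$, with $C_{p^k}$-equivariant Frobenius maps $\varphi\colon X_k\to X_{k+1}^{tC_p}$. These form a stable symmetric monoidal category $\Pgc$, defined as a lax equalizer, in which colimits and tensor products are termwise. A cyclotomic spectrum $Z$ gives a polygonic spectrum with $Z_k=Z$, and this functor is symmetric monoidal.

We call $X$ \emph{connective} if every $X_k$ is connective, and \emph{finitely supported} if $X_k=0$ for $k\gg0$. There are cofiber sequences
\[ X_{\ge K}\to X\to X_{<K}, \]
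where the outer objects keep the indicated terms and are zero elsewhere.
\end{rec}

\begin{dfn}\label{dfn:TR}
For $X\in\Pgc$ and $j\ge0$, let
\[ \TR_j(X):=\Eq\Big(\prod_{k\ge j}X_k^{hC_{p^{k-j}}}\rightrightarrows\prod_{k\ge j}(X_{k+1}^{tC_p})^{hC_{p^{k-j}}}\Big), \]
where the two arrows are induced by $\varphi$ and by the canonical maps. With their residual $C_{p^j}$-actions and the inclusions of fixed points, these spectra form a tower. We put
\[ \TR(X):=\TR_0(X)=\map(\Ss,X), \qquad \cF(X):=\Gamma(\TR_\bullet(X)). \]
All of these functors are exact and lax symmetric monoidal. For a ring $r$ we abbreviate $\TR_j(\THH(r))$ to $\TR_j(r)$.
\end{dfn}

\begin{lem}\label{lem:TRbasic}
Let $X$ be connective. Then $\TR_j(X)=\lim_K\TR_j(X_{<K})$, and $\TR_j(X_{<K})$ has a natural finite filtration with graded pieces $(X_k)_{hC_{p^{k-j}}}$ for $j\le k<K$. In particular $\TR_j(X)$ is connective, and $\pi_0\TR_j(X)\to\pi_0X_j$ is surjective.
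\end{lem}

\begin{proof}
The limit formula is visible from the definition. If $X$ is concentrated in a single level $k>j$, then $\TR_j(X)$ is the fiber of $X_k^{hC_{p^{k-j}}}\to(X_k^{tC_p})^{hC_{p^{k-1-j}}}$. The target is $X_k^{tC_{p^{k-j}}}$ by \cite[Lemma II.4.1]{NS}, so the fiber is the homotopy orbit spectrum. The case $k=j$ is clear. Thus $\TR_j(X)$ is the limit of a sequence which begins with $X_j$ and has connective fibers, and the last assertions follow.
\end{proof}

\begin{cnstr}\label{cnstr:P}
For $Y\in\Sp^{BC_{p^j}}$, let $\iota_jY$ be the polygonic spectrum which is $0$ in levels $k<j$ and is $Y$, with the inflated action, in levels $k\ge j$. Its Frobenius is the map $Y\to Y^{hC_p}\to Y^{tC_p}$ coming from the triviality of the $C_p$-action. The functor $\iota_j$ preserves colimits. Put
\[ P_j:=\iota_j(\Ss^{\Z/p^j}), \]
so that $P_0=\Ss$. The group $C_{p^j}$ acts on $P_j$ by translation. Since $(P_{j+1})_{j+1}^{tC_p}=0$, pullback of functions defines equivariant maps $P_j\to P_{j+1}$. We record three properties.
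\begin{enumerate}
\item[(P1)] $\TR(P_\bullet\otimes X)\simeq\TR_\bullet(X)$ as towers, and $\map(P_j,X)\simeq\TR_j(X)$ as spectra. Both follow from the equalizer formula for mapping spectra, because $\Ss^{\Z/p^j}\in\Sp^{BC_{p^k}}$ is both induced and coinduced from $C_{p^{k-j}}$.
\item[(P2)] $\colim_jP_j=0$, because each term is eventually zero.
\item[(P3)] Let $j\le K$ and $H=C_{p^{K-j}}$. There is a $C_{p^j}$-equivariant isomorphism $(P_K)_{hH}\simeq(P_j)_{\ge K}$, whose composite with $(P_j)_{\ge K}\to P_j\to P_K$ is the transfer. To obtain it, apply $\iota_K$ to the norm isomorphism $(\Ss^{\Z/p^K})_{hH}\simeq(\Ss^{\Z/p^K})^{hH}=\Ss^{\Z/p^j}$.
\end{enumerate}
\end{cnstr}

\begin{lem}\label{lem:cells}
Every connective polygonic spectrum is the colimit of a sequence $0=X^{(-1)}\to X^{(0)}\to\cdots$ in which $X^{(s)}/X^{(s-1)}$ is a sum of objects of the form $\Sigma^sP_j$.
\end{lem}

\begin{proof}
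By (P1) and Lemma \ref{lem:TRbasic}, any $s$-connective polygonic spectrum receives a map from a sum of objects $\Sigma^sP_j$ which is surjective on $\pi_s$ in every level. The cofiber is $(s+1)$-connective. Apply this successively to the quotients $X/X^{(s-1)}$.
\end{proof}

\subsection{Towers from functors}

Call a functor $\Phi\colon\Pgc_{\ge0}\to\Sp$ \emph{bounded} if it preserves finite colimits and there is a $c$ such that all of its values are $c$-connective. Such a functor gives a tower $\Phi(P_\bullet)$.

\begin{lem}\label{lem:functors}
Let $\Phi$ be a bounded functor.
\begin{enumerate}
\item If $\Phi$ vanishes on finitely supported objects, then $\Gamma(\Phi(P_\bullet))$ is almost zero.
\item If $L\Phi$ vanishes on finitely supported objects, then $L\Phi(\Ss)\to(L\Phi(P_j))^{hC_{p^j}}$ is an isomorphism for all $j$. Hence $L\Phi(\Ss)\simeq\Gamma(\Phi(P_\bullet))$.
\end{enumerate}
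\end{lem}

\begin{proof}
The functor $\Phi$ sends $s$-connective objects to $(c+s)$-connective spectra. Homotopy orbits for a finite group are approximated by finite colimits, up to arbitrarily connective error. So $\Phi$ preserves them, and (P3) gives $C_{p^j}$-equivariant cofiber sequences
\[ \Phi(P_K)_{hC_{p^{K-j}}}\to\Phi(P_j)\to\Phi\big((P_j)_{<K}\big). \]
In case (1) the third term vanishes, and Proposition \ref{prop:criterion} applies with $D=\Phi(P_K)$. In case (2), the first map in
\[ L\big(\Phi(P_j)_{hC_{p^j}}\big)\to L\Phi(\Ss)\to(L\Phi(P_j))^{hC_{p^j}} \]
is an isomorphism. The composite is the norm, by (P3) and because $\Phi$ is additive. It is therefore an isomorphism too.
\end{proof}

\subsection{The unit, sums and tensor products}

\begin{prop}\label{prop:unit}
The map $\cO\to\cF(\Ss)$ is an almost isomorphism.
\end{prop}

\begin{proof}
Let $M_j=\cof(\Ss\to\TR_j(\Ss))$. We check the hypothesis of Proposition \ref{prop:criterion} with $K'=K$.

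By the Segal conjecture for $C_p$, the map $\varphi\colon\Ss\to\Ss^{tC_p}$ is an isomorphism. Hence $\TR_j(\Ss)$ is the inverse limit of the spectra $\Ss^{hC_{p^{k-j}}}$ along $\varphi^{-1}\circ\mathrm{can}$. It follows that, for $j\le K$,
\[ \TR_j(\Ss)\simeq\TR_K(\Ss)^{hC_{p^{K-j}}}, \qquad \TR_j(\Ss_{<K+1})\simeq\Ss^{hC_{p^{K-j}}}. \]
Under these isomorphisms, $\TR_j(\Ss)\to\TR_j(\Ss_{<K+1})$ is obtained by taking fixed points of the projection $\TR_K(\Ss)\to\Ss$ to level $K$. That projection is an equivariant retraction of the unit, so its fiber is $M_K$. Using (P1) and (P3), we obtain $C_{p^j}$-equivariant isomorphisms
\[ (M_K)^{hC_{p^{K-j}}}\simeq\TR\big((P_j)_{\ge K+1}\big)\simeq\TR_{K+1}(\Ss)_{hC_{p^{K+1-j}}}. \]
So we may take for $D$ the connective spectrum $\TR_{K+1}(\Ss)_{hC_p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Since $\cF$ is exact, the statement about colimits reduces to sums. Given connective objects $X_\alpha$, put
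\[ \Phi(Y):=\cof\Big(\bigoplus_\alpha\TR(Y\otimes X_\alpha)\to\TR\Big(Y\otimes\bigoplus_\alpha X_\alpha\Big)\Big). \]
By Lemma \ref{lem:TRbasic}, this functor is bounded and vanishes on finitely supported objects. Lemma \ref{lem:functors}(1) now shows that $\bigoplus\cF(X_\alpha)\to\cF(\bigoplus X_\alpha)$ is an almost isomorphism.

The statement about the unit is Proposition \ref{prop:unit}. It implies that the K\"unneth map is an almost isomorphism for $X=\Ss$ and any $Y$. For $j\ge i$, the subgroup $C_{p^{k-j}}\subset C_{p^k}$ acts trivially on $\Z/p^i$, so
\[ \TR_j(P_i\otimes Y)\simeq\Ss^{\Z/p^i}\otimes\TR_j(Y). \]
The K\"unneth map for $(P_i,Y)$ is therefore the base change along $\cO\to\cO_i$ of the one for $(\Ss,Y)$, and is also an almost isomorphism. The general case follows from Lemma \ref{lem:cells} and the statement about colimits.
\end{proof}

\section{\texorpdfstring{$\TR$}{TR} and the coassembly map}\label{sec:coassembly}

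The purpose of this section is to transfer information from algebraic $K$-theory to $\TR$. We show that $\m\otimes_\cO L\TR(r)$ is a natural summand of the fiber of a coassembly map studied in \cite{BHLS}.

\begin{cnstr}
For a connective polygonic spectrum $X$, put
\[ W(X):=\bigoplus_{k\ge0}\CoInd_{C_{p^k}}^{\T}X_k. \]
Coinduction from a finite subgroup of $\T$ is a shift of induction. In particular
\[ (\CoInd_{C_{p^{k+1}}}^{\T}X_{k+1})^{tC_p}\simeq\CoInd_{C_{p^k}}^{\T}(X_{k+1}^{tC_p}), \qquad (\CoInd_{1}^{\T}X_0)^{tC_p}=0. \]
So the maps $\varphi$ make $W(X)$ a $(-1)$-connective cyclotomic spectrum. The functor $W$ preserves colimits. Up to a shift it is the $p$-typical form of the left adjoint considered in \cite{KMN}. For a connective cyclotomic spectrum $Z$, the projection formula gives $W(Z)\simeq Z\otimes W(\Ss)$.

If $X$ is finitely supported, then the equalizer computing $\TC(W(X))$ is the equalizer defining $\TR(X)$. For general $X$ we obtain a natural map
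\[ \TC(W(X))\to\lim_K\TC(W(X_{<K}))=\TR(X). \]
\end{cnstr}

We recall that $\TC$ sends connective cyclotomic spectra to $(-1)$-connective spectra, and preserves colimits of connective cyclotomic spectra \cite[Theorem 2.7]{CMM}.

\begin{prop}\label{prop:torsion}
Let $X$ be a connective polygonic spectrum with $L$-acyclic terms. There are natural isomorphisms
\[ L\TR(X)\simeq(L\TR_j(X))^{hC_{p^j}}\simeq\cF(X), \qquad L\TC(W(X))\simeq\m\otimes_\cO L\TR(X). \]
\end{prop}

\begin{proof}
Consider the bounded functors $\Phi(Y)=\TC(W(Y\otimes X))$ and $\Phi'(Y)=\TR(Y\otimes X)$. For finitely supported $Y$, the map $\Phi(Y)\to\Phi'(Y)$ is an isomorphism, and both sides are $L$-acyclic by Lemma \ref{lem:TRbasic}. Lemma \ref{lem:functors}(2) gives the first two isomorphisms, and also gives $L\TC(W(X))\simeq\Gamma(\Phi(P_\bullet))$.

By Lemma \ref{lem:functors}(1), applied to the cofiber of $\Phi\to\Phi'$, the map $\Gamma(\Phi(P_\bullet))\to\cF(X)$ is an almost isomorphism. Finally $\Phi$ preserves colimits, so $\colim_j\Phi(P_j)=0$ by (P2). Lemma \ref{lem:defect} then shows that $\m\otimes_\cO\Gamma(\Phi(P_\bullet))\simeq\Gamma(\Phi(P_\bullet))$.
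\end{proof}

If $r$ is a connective $L$-acyclic $\E_1$-ring, then $\THH(r)$ is $L$-acyclic. Thus $L\TR(r)$ is an $\cO$-module, and an $\cO$-algebra if $r$ is commutative. This defines the map in Theorem \ref{thm:B}.

For a $T(n)$-local $\E_1$-ring $R$, write
\[ \mathrm{N}(R):=\fib\big(LK(R^{B\Z})\to LK(R)^{B\Z}\big). \]

\begin{rec}\label{rec:BHLS}
We use the following three results.
\begin{enumerate}
\item Let $r$ be a connective $L$-acyclic $\E_1$-ring and let $R=L_{T(n)}r$. Localization and the cyclotomic trace give natural isomorphisms
\[ LK(R)\simeq L\TC(r), \qquad \mathrm{N}(R)\simeq L\fib\big(\TC(r^{B\Z})\to\TC(r)^{B\Z}\big). \]
This is \cite[Theorem 6.1, Corollary 6.3]{BHLS}. It rests on the purity theorem of \cite{LMMT,CMNN}, which says that $LK$ inverts $T(n)\oplus T(n+1)$-equivalences of $\E_1$-rings, and on \cite{Levy}.
\item The fiber of the coassembly map $\THH(\Ss^{B\Z})\to\Ss^{B\Z}$ is the cyclotomic spectrum $U\otimes\Sigma^{-1}\Lambda$ \cite[Proposition 3.19]{BHLS}. Here $U$ is a countably infinite sum of copies of $\Ss$, and $\Lambda=\bigoplus_k\Ss[\T/C_{p^k}]$. The Frobenius of $\Lambda$ is a sum of isomorphisms from each summand to the Tate construction of the next, and this property determines $\Lambda$ up to isomorphism \cite[Lemma 2.7]{BHLS}.
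\item For a connective $\E_1$-ring $r$, the spectrum $\TC(r)$ lies in the thick subcategory generated by the fiber of $\TC(r^{B\Z})\to\TC(r)^{B\Z}$ \cite[Corollary 3.21]{BHLS}.
\end{enumerate}
\end{rec}

\begin{cor}\label{cor:N}
For connective $L$-acyclic $\E_1$-rings $r$ there is a natural isomorphism
\[ \mathrm{N}(L_{T(n)}r)\simeq U\otimes\big(\m\otimes_\cO L\TR(r)\big). \]
In particular, a $T(n)$-equivalence between such rings induces an almost isomorphism on $L\TR$.
\end{cor}

\begin{proof}
By the Segal conjecture and Recollection \ref{rec:BHLS}(2), we have $W(\Ss)\simeq\Sigma^{-1}\Lambda$. Since $\THH$ is symmetric monoidal, the fiber of $\THH(r^{B\Z})\to\THH(r)^{B\Z}$ is therefore $U\otimes W(\THH(r))$. Apply $L\TC$, and use Recollection \ref{rec:BHLS}(1) and Proposition \ref{prop:torsion}.
\end{proof}

\section{\texorpdfstring{$\TR$}{TR} of the \texorpdfstring{$T(n)$}{T(n)}-local sphere}\label{sec:sphere}

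We now prove Theorems \ref{thm:B} and \ref{thm:C}. The results so far will show that the $\cO$-algebra in Theorem \ref{thm:B} is almost idempotent, so the remaining task is to show that it is almost faithful. Throughout this section $Q:=\tau_{\ge0}\one$, with the trivial $\T$-action.

\subsection{Faithfulness}

\begin{lem}\label{lem:model}
There is a connective $L$-acyclic commutative algebra $r$ such that $\Ss\to r$ is a $T(n)$-equivalence, together with a map of commutative algebras $r\to Q^{tC_p}$.
\end{lem}

\begin{proof}
The spectrum $\one^{tC_p}$ is $L$-acyclic by Kuhn's theorem. So is $(\tau_{<0}\one)^{tC_p}$, since the homotopy orbits of $\tau_{<0}\one$ are a colimit of $L$-acyclic spectra and its homotopy fixed points are bounded above. Hence $Q^{tC_p}$ is $L$-acyclic. Now take
\[ r:=\tau_{\ge0}\big(\Ss_{T(n)}\times_{L_{T(n)}(Q^{tC_p})}Q^{tC_p}\big). \]
All three terms of the pullback are $L$-acyclic, and $r\to\Ss_{T(n)}$ is a $T(n)$-equivalence.
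\end{proof}

\begin{prop}\label{prop:faithful}
Let $r$ be as in Lemma \ref{lem:model}, and let $N$ be an $\cO$-module. If $N\otimes_\cO L\TR(r)$ is almost zero, then $N$ is almost zero.
\end{prop}

\begin{proof}
Write $\prod'_k$ for the reduced product $\colim_K\prod_{k\ge K}$. Define towers of commutative algebras by
\[ G_j:=\rprod(Q^{tC_p})^{hC_{p^{k-j}}}, \qquad H_j:=\rprod Q^{hC_{p^{k+1-j}}}, \qquad H'_j:=\rprod\cO_j. \]
On the $k$th factors of $G_j$ and $H_j$, the action is the residual action of $C_{p^{k+1}}/C_{p^{k+1-j}}=C_{p^j}$. There are maps of towers of commutative algebras
\[ \TR_\bullet(r)\to G\leftarrow H\to H'. \]
The second is the canonical map, and the third is induced by $Q\to\one$ and the definition of $\cO_j$. To construct the first, recall that $\THH(r)$ is the free commutative algebra with $\T$-action on $r$ \cite[Proposition IV.2.2]{NS}. So $r\to Q^{tC_p}$ extends to a $\T$-equivariant map $\THH(r)\to Q^{tC_p}$, where $\T\cong\T/C_p$ acts residually on the target. Take fixed points, and compose with the projections $\TR_j(r)\to\THH(r)^{hC_{p^{k-j}}}$.

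Since $\Gamma(G)$ is an algebra over $L\TR(r)$, the module $N\otimes_\cO\Gamma(G)$ is almost zero.

By \cite[Lemma II.4.1]{NS}, the fiber of $H_j\to G_j$ is $D_j:=\prod'_kQ_{hC_{p^{k+1-j}}}$, which is connective. Homotopy orbits for a finite group commute with products of connective spectra, so $D_j\simeq(D_K)_{hC_{p^{K-j}}}$ for $j\le K$. By Proposition \ref{prop:criterion}, the map $\Gamma(H)\to\Gamma(G)$ is an almost isomorphism. It follows that $N\otimes_\cO\Gamma(H)$ is almost zero, and hence so is $N\otimes_\cO\Gamma(H')$.

Finally, fixed points for a finite group commute with products and colimits of $L$-local spectra. Thus $\Gamma(H')=\prod'_k\cO$, with the diagonal $\cO$-algebra structure. The map $\cO\to\prod'_k\cO$ is a filtered colimit of split injections of $\cO$-modules. So
\[ V_*(\m\otimes_\cO N)\to V_*\big(\m\otimes_\cO N\otimes_\cO\Gamma(H')\big)=0 \]
is injective, and $\m\otimes_\cO N=0$.
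\end{proof}

\subsection{The universal defect}

The following statement contains Theorem \ref{thm:B}.

\begin{thm}\label{thm:universal}
Let $r'$ be a connective $L$-acyclic commutative algebra such that $\Ss\to r'$ is a $T(n)$-equivalence. Then $\cO\to L\TR(r')$ is an almost isomorphism.
\end{thm}

\begin{proof}
Let $r$ be as in Lemma \ref{lem:model}. The maps $r\to r\otimes r'\leftarrow r'$ are $T(n)$-equivalences of connective $L$-acyclic rings. By Corollary \ref{cor:N} we may therefore assume that $r'=r$. Consider
\[ L\TR(r)\to L\TR(r)\otimes_\cO L\TR(r)\to L\TR(r\otimes r), \]
where the first map is the inclusion of one factor. The second map is an almost isomorphism by Theorem \ref{thm:D}. The composite is induced by the $T(n)$-equivalence $r\to r\otimes r$, so it is an almost isomorphism by Corollary \ref{cor:N}. Hence the first map is one as well. In other words, the cofiber $N$ of $\cO\to L\TR(r)$ satisfies the hypothesis of Proposition \ref{prop:faithful}, and so it is almost zero.
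\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Corollary \ref{cor:N} and Theorem \ref{thm:universal} give $\mathrm{N}(\Ss_{T(n)})\simeq U\otimes\m$, which is the first assertion. It shows at once that (1) implies (2).

Suppose that (2) holds. Then $X\otimes LK(\Ss_{T(n)})=0$, by parts (1) and (3) of Recollection \ref{rec:BHLS}. If $R$ is $L$-acyclic, purity gives $LK(R)\simeq LK(L_{T(n)}R)$, and this is a module over $LK(\Ss_{T(n)})$. So (1) holds.

The equivalence of (2) and (3) follows from Example \ref{exm:galois}.
\end{proof}

\section{The telescopic sphere}\label{sec:main}

In this section we pass from the universal $\Z_p$-extension to the cyclotomic one, and prove Theorem \ref{thm:A}. We begin with a construction of twisted Hochschild homology for commutative algebras in which the twist is easy to undo. For general bimodules, see \cite{LM,KMN}.

\subsection{Twisted Hochschild homology}

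\begin{cnstr}\label{cnstr:twisted}
Let $r$ be a connective commutative algebra with an automorphism $\gamma$, viewed as a functor $B\Z\to\CAlg(\Sp)$. Using left Kan extension along $q_k\colon B\Z\to BC_{p^k}$, put
\[ \THH(r;\gamma)_k:=(q_k)_!\,r\in\CAlg(\Sp)^{BC_{p^k}}. \]
Its underlying algebra is the colimit of $r$ over the circle $E_k$. This is $r\otimes_{r\otimes r}r$, with one of the two multiplication maps twisted by $\gamma^{p^k}$.

To define the Frobenius, let $\Z\times C_p$ act on $\THH(r;\gamma)_{k+1}$ through the sum map to $C_{p^{k+1}}$. The $\Z$-equivariant unit $r\to\THH(r;\gamma)_{k+1}$ extends to a $\Z\times C_p$-equivariant algebra map out of $r^{\otimes C_p}$. Together with the Tate diagonal, this gives a $\Z$-equivariant algebra map
\[ r\to(r^{\otimes C_p})^{tC_p}\to\THH(r;\gamma)_{k+1}^{tC_p}. \]
We let $\varphi\colon\THH(r;\gamma)_k\to\THH(r;\gamma)_{k+1}^{tC_p}$ be its adjoint.

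This defines a connective commutative algebra $\THH(r;\gamma)$ in $\Pgc$. The construction is functorial and preserves filtered colimits. For the trivial action it gives the polygonic spectrum underlying $\THH(r)$, by \cite[Corollary IV.2.3]{NS}. We write $\TR_j(r;\gamma)$ for $\TR_j(\THH(r;\gamma))$. Restricting the construction to $p^j\Z\subset\Z$ shows that $\TR_j(r;\gamma)\simeq\TR(r;\gamma^{p^j})$.
\end{cnstr}

Suppose that a tower $M$ has an additional action of $C_{p^i}$. Let $M^{\mathrm{tw}}$ be the tower, defined for $j\ge i$, which has the same terms and maps, and in which $C_{p^j}$ acts through the graph homomorphism $C_{p^j}\to C_{p^j}\times C_{p^i}$.

\begin{lem}\label{lem:untwist}\hfill
\begin{enumerate}
\item If $\Gamma(M)$ is almost zero, then so is $\Gamma(M^{\mathrm{tw}})$.
\item If $\gamma$ is the generator of an action of $C_{p^i}$ on $r$, then $\TR_\bullet(r;\gamma)\simeq\TR_\bullet(r)^{\mathrm{tw}}$ as towers of commutative algebras. This is natural in $r$ and compatible with increasing $i$.
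\end{enumerate}
\end{lem}

\begin{proof}
For (1), we have $M^{\mathrm{tw}}\simeq(M\otimes\Ss[\Z/p^i])_{hC_{p^i}}$, where $C_{p^j}$ acts on $\Z/p^i$ by translation and $C_{p^i}$ acts by the inverse translation. Now apply Lemma \ref{lem:gamma}.

For (2), perform Construction \ref{cnstr:twisted} with the trivial $\Z$-action. By functoriality, all the objects and maps in it carry an additional $C_{p^i}$-action. For $k\ge i$, restrict these actions along the graphs $C_{p^k}\to C_{p^k}\times C_{p^i}$ and $\Z\to\Z\times C_{p^i}$. The action of $\Z$ on $r$ becomes the action by $\gamma$. The $k$th term becomes $E_k\otimes r$ with the diagonal action, which is $(q_k)_!q_k^*r=\THH(r;\gamma)_k$. The subgroup $C_p\subset C_{p^{k+1}}$ maps trivially to $C_{p^i}$, so the restricted Frobenius is the one defined in Construction \ref{cnstr:twisted} for $\gamma$.

For $j\ge i$, the formula for $\TR_j$ involves only the levels $k\ge j$, and only fixed points for the subgroups $C_{p^{k-j}}$, which map trivially to $C_{p^i}$. So the restriction changes nothing but the residual action of $C_{p^j}$, and it changes that as claimed.
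\end{proof}

\subsection{The cyclotomic towers}

\begin{rec}\label{rec:cyclotomic}
Let $\delta=1$ if $p$ is odd and $\delta=2$ if $p=2$. Then $(\Z/p^{j+\delta})^\times=\Delta\times C_{p^j}$, where $\Delta$ is the torsion subgroup of $\Z_p^\times$ and $C_{p^j}$ is generated by $\gamma=1+p^\delta$. In terms of the cyclotomic extensions of \cite{CSY}, the towers from the introduction are
\[ A_j=\Ss_{T(n)}[\omega^{(n)}_{p^{j+\delta}}]^{h\Delta}, \qquad B_j=\one[\omega^{(n+1)}_{p^{j+\delta}}]^{h\Delta}. \]
They are $\Z_p$-Galois extensions. Cyclotomic completion is the functor $Y\mapsto Y\otimes B_\infty^{h\Z}$ \cite[Proposition 6.19]{BCSY}. So by Example \ref{exm:galois} we have
\[ C=\m\otimes_\cO\one, \]
where $\one=\Gamma(B_\bullet)$ is an $\cO$-algebra by way of the cyclotomic tower.

Cyclotomic redshift \cite{BMCSY} provides, for a $T(n)$-local commutative algebra $R$, natural $(\Z/p^m)^\times$-equivariant isomorphisms of commutative $LK(R)$-algebras
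\[ LK(R)[\omega^{(n+1)}_{p^m}]\simeq LK\big(R[\omega^{(n)}_{p^m}]\big), \]
compatible as $m$ varies. Taking $\Delta$-fixed points gives an isomorphism of towers
\begin{equation}\label{eq:redshift}
LK(R)\otimes B_\bullet\simeq LK(R\otimes A_\bullet),
\end{equation}
where the tensor product on the right is $T(n)$-local. To see that $LK$ commutes with these fixed points, apply the case $m=\delta$ to $R\otimes A_j$, noting that $(R\otimes A_j)[\omega^{(n)}_{p^\delta}]=R[\omega^{(n)}_{p^{j+\delta}}]$.
\end{rec}

We will also use Galois descent in the following form. If $N$ is an $L$-local $B_i$-module with a semilinear action of $C_{p^i}$, then $B_i\otimes N^{hC_{p^i}}\simeq N$. This holds because $B_i$ is dualizable and $B_i\otimes B_i\simeq\prod_{C_{p^i}}B_i$.

Put $a_i=\tau_{\ge0}A_i$, so that $a=\colim_ia_i$. These rings are connective and $L$-acyclic. From \eqref{eq:redshift} and Recollection \ref{rec:BHLS}(1) we obtain maps of commutative algebras
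\[ u_{i,j}\colon B_i\to LK(A_i)\simeq L\TC(a_i)\to L\TR(a_i)\to L\TR_j(a_i). \]
They are compatible in $i$ and $j$, and are equivariant for $C_{p^j}\times C_{p^i}$, with the first factor acting trivially on $B_i$. For fixed $i$, we regard them as a $C_{p^i}$-equivariant map of towers $u_i\colon B_i\to L\TR_\bullet(a_i)$ with constant source.

\begin{lem}\label{lem:finitelevel}
The map $\Gamma(u_i)\colon\cO\otimes B_i\to L\TR(a_i)$ is an almost isomorphism.
\end{lem}

\begin{proof}
After tensoring with $\m$ we have a map of $B_i$-modules with semilinear $C_{p^i}$-actions. By Galois descent it suffices to consider the map on fixed points, which is the composite
\[ \m\to\m\otimes_\cO L\TR(a_0)\to\big(\m\otimes_\cO L\TR(a_i)\big)^{hC_{p^i}}. \]
The first map is an isomorphism by Theorem \ref{thm:universal}. By Corollary \ref{cor:N}, the second is a retract of $\mathrm{N}(A_0)\to\mathrm{N}(A_i)^{hC_{p^i}}$. This is an isomorphism, by \eqref{eq:redshift} applied to $R=A_0$ and to $R=A_0^{B\Z}$.
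\end{proof}

\subsection{The pullback square}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:untwist}(2), twisting $u_i$ gives a map of towers $B_i^{\mathrm{tw}}\to L\TR_\bullet(a_i;\gamma)$. By Lemmas \ref{lem:finitelevel} and \ref{lem:untwist}(1), the induced map of $\cO$-algebras
\[ \colim_{j\ge i}B_i^{hC_{p^j}}\to\cF(\THH(a_i;\gamma)) \]
is an almost isomorphism. Here $C_{p^j}$ acts on $B_i$ through its quotient $C_{p^i}$.

Now take the colimit over $i$. The pairs with $i=j$ are cofinal among the pairs $i\le j$, so the source becomes the $\cO$-algebra $\Gamma(B_\bullet)=\one$. For the target, the map
\[ \colim_i\cF(\THH(a_i;\gamma))\to\cF(\THH(a;\gamma)) \]
is an almost isomorphism by Theorem \ref{thm:D}. The terms of $\THH(a;\gamma)$ are $a$-modules, hence $L$-acyclic, so $\cF(\THH(a;\gamma))=L\TR(a;\gamma)$ by Proposition \ref{prop:torsion}. We have produced an almost isomorphism of commutative $\cO$-algebras
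\[ \one\to L\TR(a;\gamma), \]
which is necessarily the unit map. In particular, the $\cO$-algebra structure on the target factors through $\one$. Applying $\m\otimes_\cO-$ therefore gives the map
\begin{equation}\label{eq:C}
C\to C\otimes L\TR(a;\gamma)\simeq\m\otimes_\cO L\TR(a;\gamma),
\end{equation}
and this is an isomorphism. It is the map between the vertical fibers of the square in Theorem \ref{thm:A}, so that square is a pullback.

For the last assertion, $u_{j,j}$ gives a $C_{p^j}$-equivariant algebra map $B_j\to L\TR_j(a;\gamma)$. The fixed points of the target are $L\TR(a;\gamma)$, by Proposition \ref{prop:torsion}. Galois descent then gives $B_j\otimes L\TR(a;\gamma)\simeq L\TR_j(a;\gamma)\simeq L\TR(a;\gamma^{p^j})$.
\end{proof}

\begin{cor}\label{cor:fiber}
For every bounded below spectrum $Y$ there is a natural fiber sequence
\[ L\TC\big(Y\otimes W(\THH(a;\gamma))\big)\to LY\to(LY)\cyc. \]
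Moreover, base change along $\one\to L\TR(a;\gamma)$ is a tensor equivalence from the $T(n+1)$-local spectra with vanishing cyclotomic completion to the $T(n+1)$-local $L\TR(a;\gamma)$-modules with vanishing cyclotomic completion.
\end{cor}

\begin{proof}
By \eqref{eq:C} and Proposition \ref{prop:torsion}, we have $C\simeq L\TC(W(\THH(a;\gamma)))$. Since $\TC$ preserves uniformly bounded below colimits, tensoring with $Y$ gives the fiber sequence.

If $X\cyc=0$, then $X\simeq X\otimes C$, and so $X\to X\otimes L\TR(a;\gamma)$ is an isomorphism by \eqref{eq:C}. Base change is thus fully faithful on these objects. Its right adjoint is conservative, so it is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ht2}]
Take $n=1$. The infinite cyclotomic extension of $\Ss_{T(1)}$ is $\mathrm{KU}$, with $\Z_p^\times$ acting by Adams operations \cite{CSY}. So $A_\infty$ is the periodic Adams summand if $p$ is odd and is $\mathrm{KO}$ if $p=2$, and $A_j=A_\infty^{hp^j\Z}$. The $p$-complete colimit of the $A_j$ is $A_\infty$. The ordinary colimit of the groups $\pi_{-1}A_j$ is $\mathbb{Q}_p$, so completion commutes with passage to the connective cover, and $a=\tau_{\ge0}A_\infty$. Now apply Theorem \ref{thm:A}, and use \cite{DHLY} to identify cyclotomic completion with $K(2)$-localization.
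\end{proof}

\end{document}
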